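\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Sph{\mathbb S}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}
\def\step#1#2{\par\smallskip\noindent\emph{Step #1. #2}\par}

\title{Regularity of isoperimetric sets in $\R^n$ with discontinuous density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study isoperimetric sets for a density which is H\"older continuous on both sides of a ${\rm C}^{1,\alpha}$ hypersurface and jumps across it. We prove that, outside a closed set of dimension at most $n-4$, the boundary is either a ${\rm C}^{1,\gamma}$ hypersurface, or is made of two ${\rm C}^{1,\gamma}$ sheets which meet along a ${\rm C}^{1,\gamma}$ edge according to Snell's law. In particular, there are no other singularities in $\R^3$. The bound improves to $n-5$ where the two values of the density differ by a factor less than $4$, and to the classical $n-8$ where this factor is large. Where the factor is close to $1$, we obtain the bound which holds for the one-phase Bernoulli problem in $\R^{n-1}$.
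\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 2$ and let $f:\R^n\to(0,+\infty)$ be a lower semicontinuous function, the \emph{density}. The weighted volume and perimeter of a set $E$ of locally finite perimeter are
\begin{align*}
V_f(E)=\int_E f\,dx\,, && P_f(E)=\int_{\partial^*E}f\,d\mathcal H^{n-1}\,.
\end{align*}
The set $E$ is \emph{isoperimetric} if both are finite and no set of the same volume has smaller perimeter. We refer to~\cite{MP,CP1} for background and for existence results. This paper is about the regularity of isoperimetric sets when $f$ is rough.

For H\"older densities the picture is by now clear. After the work of Morgan~\cite{Morgan} on Lipschitz and smoother densities, Cinti and Pratelli proved ${\rm C}^{1,\gamma}$ regularity for $f\in{\rm C}^{0,\alpha}$ in~\cite{CP1}, and reached $\gamma=\frac{\alpha}{3-2\alpha}$ in the plane in~\cite{CP2}; see~\cite{PS} for two different densities. Beck, Cinti and Seis then obtained the following result.

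\begin{theorem}[\cite{BCS}, Theorem~1.1]\label{old}
If $f\in{\rm C}^{0,\alpha}$ with $0<\alpha<1$, then the boundary of an isoperimetric set is of class ${\rm C}^{1,\frac\alpha{2-\alpha}}$ outside a set of Hausdorff dimension at most $n-8$.
\end{theorem}

These works remove the volume constraint by means of the $\eps-\eps^\beta$ property. We will need it as well, and we state it in local form.

\begin{theorem}[\cite{CP1}, Theorem~B]\label{epsbeta}
Let $E$ have locally finite perimeter, and let $f$ be $\alpha$-H\"older on the closure of a ball $B$ which meets $\partial^*E$, with $0<\alpha\leq1$. There is $C$ such that, whenever $|\eps|$ is small, some set $\widetilde E$ satisfies
\begin{align*}
\widetilde E\Delta E\Subset B\,, && V_f(\widetilde E)=V_f(E)+\eps\,, && P_f(\widetilde E)\leq P_f(E)+C|\eps|^\beta\,,
\end{align*}
where $\beta=\frac{\alpha+(n-1)(1-\alpha)}{\alpha+n(1-\alpha)}$.
\end{theorem}

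The second ingredient of all these proofs is that a continuous density is almost constant at small scales, so that $E$ almost minimizes the Euclidean perimeter. This fails as soon as $f$ jumps. The general theory then gives only measure-theoretic information, such as porosity and uniform rectifiability of the boundary~\cite{CP1,DS}.

Jumps are nevertheless a natural feature of the problem, since they describe two media in contact. Isoperimetric sets for piecewise regular densities were studied by Ca\~nete, Miranda and Vittone~\cite{CMV}, and the corresponding minimal surfaces by Li, Lin, Torres and Zhao~\cite{LLTZ}. Both papers find that the surface is refracted by the interface according to Snell's law, under a priori assumptions on its regularity there (see conditions (r1) and (r2) in~\cite[Section~2.2]{CMV}). As far as we know, this regularity has not been proved in any dimension $n\geq3$, even for two constants separated by a hyperplane. We prove it for the following class.

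\begin{definition}\label{defjump}
Let $0<\alpha\leq1$. We call $f$ a \emph{${\rm C}^{0,\alpha}$ density with a jump} if there is a properly embedded ${\rm C}^{1,\alpha}$ hypersurface $S\subset\R^n$ without boundary such that $f$ is locally $\alpha$-H\"older off $S$, and the following holds. Near each point of $S$ there are $\alpha$-H\"older functions $f_+>f_->0$ with $f=f_+$ on one open side of $S$ (the \emph{heavy} side), and $f=f_-$ on $S$ and on the other side (the \emph{light} side). For $z\in S$ we set $\delta(z)=f_-(z)/f_+(z)\in(0,1)$.
\end{definition}

\begin{main}[Regularity across a jump]\label{A}
Let $f$ be a ${\rm C}^{0,\alpha}$ density with a jump, and let $E$ be isoperimetric. There are $\gamma=\gamma(n,\alpha)>0$ and a closed set $\Sing E\subset\partial E$, empty if $n\leq3$ and of Hausdorff dimension at most $n-4$ otherwise, such that near each $x_0\in\partial E\setminus\Sing E$ one of the following holds.
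\begin{itemize}
\item[(i)] $\partial E$ is a ${\rm C}^{1,\gamma}$ hypersurface. If $x_0\in S$, it lies in the closure of the light side.
\item[(ii)] $\partial E=M_+\cup M_-$, where $M_\pm$ are ${\rm C}^{1,\gamma}$ hypersurfaces with common ${\rm C}^{1,\gamma}$ boundary $\Gamma=M_+\cap M_-\subset S$. The set $M_+\setminus\Gamma$ lies in the heavy side, and $M_-$ in the closure of the light side. The outer normals $\nu_\pm$ of the two sheets and the normal $N$ of $S$ satisfy
\begin{equation}\label{snell}
f_+\,\nu_+\cdot N=f_-\,\nu_-\cdot N\qquad\text{on }\Gamma\,.
\end{equation}
\end{itemize}
In both cases $\partial E$ is a Lipschitz graph near $x_0$.
\end{main}

Case (ii) includes the critical angle $|\nu_+\cdot N|=\delta$. There $M_-$ is tangent to the interface, and it may stick to it on one part and detach from it on another.

Our second result improves the bound on the singular set. Let $d^*$ be the least dimension in which the one-phase Alt--Caffarelli functional has a non-flat one-homogeneous minimizer. One has $5\leq d^*\leq7$ by~\cite{JS,DJ}, and $d^*=7$ by the recent preprint~\cite{OAI}.

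\begin{main}[Size of the singular set]\label{B}
There are absolute constants $0<\delta_0<\delta_1<1$ such that, in the setting of Theorem~\ref{A}, the part of $\Sing E\cap S$ where
\begin{itemize}
\item[(i)] $\delta>1/4$ has dimension at most $n-5$;
\item[(ii)] $\delta<\delta_0$ has dimension at most $n-8$;
\item[(iii)] $\delta>\delta_1$ has dimension at most $n-1-d^*$.
\end{itemize}
The set $\Sing E\setminus S$ has dimension at most $n-8$. A negative bound means that the set is empty.
\end{main}

With $d^*=7$, the dimension bound of Theorem~\ref{old} therefore survives both small and large jumps. We do not know the optimal bound for intermediate jumps, and for $\delta_0\leq\delta\leq1/4$ we do not exclude singularities in $\R^4$. Our exponent $\gamma$ is explicit, but we do not expect it to be optimal.

It is useful to compare the problem with capillarity. A minimizing drop on a hyperplane, with contact angle $\arccos\delta$, becomes a minimizer of our frozen functional once the half-space below it is added. Thus capillary surfaces, whose regularity was studied by Taylor~\cite{Taylor}, De Philippis and Maggi~\cite{DM}, and Chodosh, Edelen and Li~\cite{CEL}, form the special case in which the light sheet lies on the interface and the angle is prescribed. In that case the bound $n-5$ holds for every angle~\cite{CEL}. In general there are two free sheets and the angle is unknown. The relation is similar to the one between the one-phase Bernoulli problem and the two-phase problem of~\cite{ACF}.

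The main step towards Theorem~\ref{A} is an improvement of flatness which is uniform up to the critical angle, where the light sheet no longer determines the position of the edge. We use the viscosity linearization of Savin and De Silva~\cite{Savin,DeSilva}, which was applied to capillarity in~\cite{DFM}. Instead of a Harnack inequality at the edge, we use relaxed limits in the sense of~\cite{BP} and a comparison argument for the limit system. Theorem~\ref{B}(i) extends the Gauss--Bonnet argument of~\cite{Almgren,CEL} to surfaces with a crease of variable angle. For Theorem~\ref{B}(iii) we show that, when the jump is small, a singular cone in low dimension must be a capillary cone, and then we apply a result of~\cite{CEL}.

\subsection{Notation}
We write $P(E;U)$ for the Euclidean perimeter in $U$, $\nu$ for the outer normal, and $\partial E$ for the support of the perimeter measure. Inclusions between sets of finite perimeter are meant up to null sets, so $\chi_E$ is constant on any connected open set which misses $\partial E$. We put $H^\pm=\{\pm x_n>0\}$, $H^0=\{x_n=0\}$ and $B_r=B_r(0)$. Vectors of $H^0$ are called \emph{horizontal}. We say that $E$ is \emph{$\eps$-close to $W$} in an open set $U$ if
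\[
(E\Delta W)\cap U\subset\{x:\dist(x,\partial W)\leq\eps\}\,.
\]
The constant $C$ may change from line to line. Finally, we fix the exponents
\begin{align*}
\sigma=n\beta-(n-1)=\frac\alpha{\alpha+n(1-\alpha)}\leq\alpha\,, && \gamma=\frac\sigma{4n+4}\,.
\end{align*}

\section{Proof of the main result}

In this section we prove Theorem~\ref{A}. If $\partial^*E\subset S$, then $\chi_E$ is locally constant off $S$. Hence $\partial E$ coincides with $S$ near each of its points, and both Theorems~\ref{A} and~\ref{B} are trivial. From now on we assume that $\partial^*E\not\subset S$.

\subsection{The frozen problem}
Given $0<\delta\leq1$, let $w=1$ on $H^+$ and $w=\delta$ elsewhere, and let
\[
J(E;U)=\int_{\partial^*E\cap U}w\,d\mathcal H^{n-1}=\delta P(E;U)+(1-\delta)P(E;U\cap H^+)\,.
\]
The second expression shows that $J$ is lower semicontinuous and that $J(E\cap F)+J(E\cup F)\leq J(E)+J(F)$. Moreover, $J$ does not change if $E$ is replaced by its complement.

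\begin{definition}
A set $E$ is an \emph{$\omega$-almost minimizer} in an open set $\Omega$ if
\[
J(E;U)\leq J(F;U)+\omega P(E\Delta F)\qquad\text{whenever }E\Delta F\Subset U\Subset\Omega\,.
\]
It is a \emph{$\Lambda$-minimizer} if this holds with the error $\Lambda|E\Delta F|$, and a \emph{minimizer} if it holds with no error. When $J$ is replaced by $P$ we add the words ``of the perimeter''. We set
\begin{align*}
M_+=\overline{\partial E\cap H^+}\,, && M_-=\partial E\setminus H^+\,, && \Gamma=M_+\cap M_-\subset H^0\,.
\end{align*}
For an isoperimetric set we use the same symbols near $S$, with the heavy side in place of $H^+$.
\end{definition}

In a ball of radius $r$, a $\Lambda$-minimizer is a $C\Lambda r$-almost minimizer. We will use the classical regularity theory in the following form; see~\cite{Tam} and~\cite[Part~III]{Maggi}.

\begin{theorem}\label{classical}
Let $0<\sigma\leq1$, and let $E$ be a $\lambda r^\sigma$-almost minimizer of the perimeter in every ball $B_r(x)\subset B_1$. Then $\partial E$ is of class ${\rm C}^{1,\sigma/2}$ outside a closed set of dimension at most $n-8$. If $E$ is $\eps$-close to $\{x\cdot\nu_0<0\}$ in $B_1$ and $\eps+\lambda$ is small, then $\partial E\cap B_{1/2}$ is a graph over $\nu_0^\perp$ and $\|\nu-\nu_0\|_{{\rm C}^{0,\sigma/2}}\leq C(\eps+\lambda)^{1/2}$. If $n\leq7$, every nontrivial minimizer of the perimeter in $\R^n$ is a half-space.
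\end{theorem}

We also use the \emph{maximum principle} for a $\Lambda$-minimizer $E$ of the perimeter. If $\Phi$ is smooth, $\nabla\Phi(x)\neq0$ and
\[
\mathcal M\Phi(x):=\Div\frac{\nabla\Phi}{|\nabla\Phi|}(x)>\Lambda\,,
\]
then $x$ is not a local maximum point of $\Phi|_{\partial E}$. For $\Phi=x\cdot\nu_0-\eps\psi$ one has $\mathcal M\Phi=-\eps\Delta_{\nu_0^\perp}\psi+O(\eps^2)$.

For $z\in S$, take orthonormal coordinates centered at $z$ in which the heavy side is $\{x_n>\phi(x')\}$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. We set $\Psi_z(x)=(x',x_n-\phi(x'))$.

\begin{lemma}\label{almost}
Let $E$ be isoperimetric. For small $r$, the set $E$ is a $Cr^\sigma$-almost minimizer of the perimeter in every ball $B_r(x)$ which misses $S$. For $z\in S$, the set $\Psi_z(E)$ is a $Cr^\sigma$-almost minimizer in $B_r$, with $\delta=\delta(z)$. Both statements are locally uniform in $x$ and $z$.
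\end{lemma}
\begin{proof}
Let $E\Delta F$ lie in a small ball of radius $2r$. We restore the volume of $F$ by Theorem~\ref{epsbeta}, in a fixed ball away from $S$ and from the point under consideration. By the isoperimetric inequality,
\[
P_f(E)-P_f(F)\leq C|E\Delta F|^\beta\leq Cr^\sigma|E\Delta F|^{\frac{n-1}n}\leq Cr^\sigma P(E\Delta F)\,.
\]
Only $\partial^*E\,\Delta\,\partial^*F$ contributes to the left-hand side, and this set lies in $\partial^*(E\Delta F)$ up to a null set. Hence freezing $f$, or freezing $f_\pm$ and applying $\Psi_z$, produces an error of at most $Cr^\alpha P(E\Delta F)$.
\end{proof}

\begin{lemma}\label{density}
Let $E$ be an $\omega$-almost minimizer in $\Omega$, let $B=B_r(x)\Subset\Omega$, and let $a>0$. The following holds with $C=C(n,a)$.
\begin{itemize}
\item[(a)] If $\delta\geq a$ and $\omega\leq a/4$, then $P(E;B)\leq Cr^{n-1}$. If also $x\in\partial E$, then $B\cap E$ and $B\setminus E$ have volume at least $r^n/C$.
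\item[(b)] If $\delta\leq1-a$, $\omega\leq a/4$ and $x\in M_+$, then $B\cap H^+\cap E$ and $(B\cap H^+)\setminus E$ have volume at least $r^n/C$.
\item[(c)] If $B$ misses $M_+$ or lies in $H^+$, then $E$ is an $(\omega/\delta)$-almost minimizer of the perimeter in $B$. Likewise, a $\Lambda$-minimizer is a $(\Lambda/\delta)$-minimizer of the perimeter in such a ball.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows from the usual comparison with $E\setminus B_\rho(x)$ and $E\cup B_\rho(x)$.

For (b), let $G=E\cap H^+\cap B_\rho(x)$, $m(\rho)=|G|>0$ and $p=P(E;B_\rho(x)\cap H^+)$. For a.e.\ $\rho$ the trace of $G$ on $H^0$ has area at most $p+m'$, so $P(G)\leq2(p+m')$. Comparison with $E\setminus G$ gives $p\leq m'+(\delta+2\omega)(p+m')$. Hence $aP(G)\leq8m'$, so $m^{(n-1)/n}\leq Cm'$, and we integrate. The same argument applies to the complement.

For (c), only the case $B\cap M_+=\emptyset$ needs a proof. Up to taking the complement, $E$ misses $B\cap H^+$. If $E\Delta F\Subset B$, the competitor $F'=F\setminus(B\cap H^+)$ satisfies $J(F';B)=\delta P(F';B)\leq\delta P(F;B)$. Moreover, $E\Delta F'=(E\Delta F)\setminus H^+$ has no more volume or perimeter than $E\Delta F$. Since $J(E;B)=\delta P(E;B)$, the claim follows.
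\end{proof}

Part (a), lower semicontinuity and gluing along spheres give compactness, as in~\cite[Theorem~21.14]{Maggi}. Namely, let $E_k$ be $\omega_k$-almost minimizers with $\omega_k\to0$ and $\delta_k\to\delta\in(0,1]$. Then a subsequence converges in $L^1_{\rm loc}$ to a minimizer $E$, the measures $J(E_k;\cdot)$ converge weakly, and the boundaries converge locally in the Hausdorff sense. If $\delta<1$, part (b) shows that limits of points of $\Gamma(E_k)$ belong to $\Gamma(E)$.

\subsection{Improvement of flatness}
We now introduce the model solutions. Let $e$ be a horizontal unit vector, and let $\theta_\pm\in[0,\pi]$ satisfy
\begin{equation}\label{snellW}
\cos\theta_+=\delta\cos\theta_-\,.
\end{equation}
We write $s_\pm=\sin\theta_\pm$ and $c_\pm=\cos\theta_\pm$, and we put $L=H^0\cap e^\perp$ and
\begin{align*}
\nu_\pm=s_\pm e+c_\pm e_n\,, && \eta_\pm=\pm(s_\pm e_n-c_\pm e)\,, && \Pi_\pm=\{y+t\eta_\pm:\,y\in L,\ t\geq0\}\,.
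\end{align*}
The \emph{wedge} $W$ is the cone with boundary $\Pi_+\cup\Pi_-$ and outer normal $\nu_\pm$ on $\Pi_\pm$. Its complement is again a wedge. The values $\theta_-=0$ and $\theta_-=\pi$ correspond to the critical angle. We write $x=(y,x_e,x_n)$ with $y\in L$ and $x_e=x\cdot e$, and we set $|W-W'|=|\nu_+-\nu'_+|+|\nu_--\nu'_-|$.

The dihedral angle of a wedge is between $\pi/2$ and $3\pi/2$. Hence, if $\partial E\cap B_r$ lies within $\eps r$ of $\partial W$, and both $\eps$ and $r^{-n}|(E\Delta W)\cap B_r|$ are small, then $E$ is $\eps r$-close to $W$ in $B_r$. We use this fact without further mention.

For $0<a<1$, we call $W$ \emph{$a$-admissible} if $\delta\leq1-a$ or $s_-\geq a$. In both cases $s_+\geq a$. The second alternative is needed only for Theorem~\ref{B}(iii).

\begin{lemma}\label{location}
Let $E$ be an $\omega$-almost minimizer in $B_1$ with $\omega\leq a/4$, which is $\eps$-close in $B_1$ to an $a$-admissible wedge. Then $M_\pm\cap B_{3/4}$ lies within $C(n,a)\eps$ of $\Pi_\pm$, and $\Gamma\cap B_{3/4}$ lies within $C(n,a)\eps$ of $L$.
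\end{lemma}
\begin{proof}
A point with $x_n\leq0$ which is within $\eps$ of $\Pi_+$ is within $C\eps$ of $L$, because $s_+\geq a$. This proves the claim for $M_-$, and the same argument works for $M_+$ if $s_-\geq a$. Suppose instead that $\delta\leq1-a$, and let $x\in M_+\cap B_{3/4}$ with $d=\dist(x,\Pi_+)>2\eps$. Then $\chi_E$ is constant on $B_{d/4}(x)\cap\{x_n>\eps\}$. Lemma~\ref{density}(b) gives $d^n\leq C\eps d^{n-1}$, that is, $d\leq C\eps$. The claim for $\Gamma$ follows from the one for $M_+$.
\end{proof}

The next lemma is Snell's law in the viscosity sense. It does not ask on which side of its boundary $E$ lies.

\begin{lemma}\label{edge}
Let $E$ be a $\Lambda$-minimizer near $x_0\in\Gamma$. Let $e$ be a horizontal unit vector, $\vartheta_+\in(0,\pi)$ and $\vartheta_-\in[0,\pi)$. If
\[
(x-x_0)\cdot(\sin\vartheta_\pm\,e+\cos\vartheta_\pm\,e_n)\leq o(|x-x_0|)\qquad\text{for }x\in M_\pm\,,
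\]
then $\cos\vartheta_+\leq\delta\cos\vartheta_-$.
\end{lemma}
\begin{proof}
Take $x_0=0$ and suppose that $\cos\vartheta_+>\delta\cos\vartheta_-$. In the cylinder $Q=\{|y|<1,\,|x_n|<1\}$ consider
\[
g=2|y|^2-1+(K+2)|x_n|-Kx_n^2\,,
\]
so that $g(0)=-1$ and $g\geq1$ on $\partial Q$. Define $T$ by $T\cap H^\pm=\{x_e+x_n\cot\vartheta_\pm<\kappa g\}\cap H^\pm$. Let $X^\pm$ be the outer normal of this graph, extended so as to be independent of $x_e$. If $\vartheta_-=0$, we take instead $T\supset H^-$ and $X^-=e_n$. We fix $K$ large and then $\kappa>0$ small. Then $X^+_n>\delta X^-_n$ on $Q\cap H^0$, and for some $b>0$ we have $\Div X^+\geq b$ in $Q\cap H^+$. If $\vartheta_->0$, we also have $\Div X^-\geq b$ in $Q\cap H^-$.

Fix a large ball $B$ centered at $\kappa e/2$. After dilating $E$ we may assume that $\Lambda<\delta b$, and that $\partial E\cap B$ misses the open cone $\{x_e+x_n\cot\vartheta_\pm>\kappa/2\}$; only the upper half of this cone is present if $\vartheta_-=0$. The cone meets $B$ in a connected set, so up to taking the complement $E$ misses it. Hence $G=(E\setminus T)\cap Q\cap B$ is compactly contained in $Q\cap B$. Moreover $|G|>0$, because $0\in M_+$ and $g(0)<0$.

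Let $\chi^\pm$ be the traces of $\chi_G$ on $H^0$ from $H^\pm$. Working in $Q\cap B$, we have
\begin{align*}
P(T\cup G;H^\pm)-P(T;H^\pm)&\geq b\,|G\cap H^\pm|\pm\int_{H^0}X_n^\pm\chi^\pm\,,\\
P(T\cup G;H^0)-P(T;H^0)&\geq\int_{H^0}X_n^-(\chi^--\chi^+)\,.
\end{align*}
The first line follows from the divergence theorem. The left-hand side of the second line equals $\int|\chi^+-\chi^-|$ if $\vartheta_->0$. If $\vartheta_-=0$, it equals $-\int\chi^+$, and $G$ misses $H^-$. Adding these inequalities with their weights,
\[
J(E)-J(E\setminus G)\geq J(T\cup G)-J(T)\geq\delta b|G|+\int_{H^0}(X_n^+-\delta X_n^-)\chi^+>\Lambda|G|\,.
\]
This contradicts the $\Lambda$-minimality of $E$.
\end{proof}

We come to the main estimate. Its constants do not depend on a lower bound for $\delta$.

\begin{proposition}\label{flat}
There is $C_0=C_0(n,a)$ such that for every $0<\tau<1/8$ the following holds when $\eps\leq\eps_0(n,a,\tau)$. Let $E$ be a $\delta\eps^2$-minimizer in $B_1$, which is $\eps$-close in $B_1$ to an $a$-admissible wedge $W$. Then there are a wedge $W'$ and a horizontal vector $\xi$, with $|\xi|+|W'-W|\leq C_0\eps$, such that $E$ is $C_0\tau^2\eps$-close to $W'+\xi$ in $B_\tau$. If $0\in\Gamma$, one can take $\xi=0$.
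\end{proposition}
\begin{proof}
It is enough to take sequences $E_k,\,W_k,\,\delta_k$ and $\eps_k\to0$ as in the statement, and to prove the conclusion along a subsequence. After a rotation, $e$ does not depend on $k$. We usually drop the index $k$, and we denote by $\delta^0,\,s^0_\pm,\,c^0_\pm$ the limits of $\delta,\,s_\pm,\,c_\pm$. By Lemma~\ref{density}(c), $E$ is an $\eps^2$-minimizer of the perimeter near every point of $\partial E\setminus\Gamma$, so the maximum principle applies there.

\step{1}{The limit functions.}
We write $\zeta=(y,t)$ for points of $\R^{n-1}$ and $D_r=\{|\zeta|<r,\,t\geq0\}$, and we call $\{t=0\}$ the edge. For $x\in M_\pm$ put
\begin{align*}
\zeta_\pm(x)=(y,\,x\cdot\eta_\pm)\,, && h_\pm(x)=\frac{x\cdot\nu_\pm}\eps\,.
\end{align*}
By Lemma~\ref{location}, $|h_\pm|\leq C$ and $x\cdot\eta_\pm\geq-C\eps$ on $M_\pm\cap B_{3/4}$. The same lemma shows that Lemma~\ref{density}(c) and Theorem~\ref{classical} apply at any fixed distance from $L$. Thus, over compact subsets of $D_{3/4}\cap\{t>0\}$, the set $M_\pm$ is a graph with small ${\rm C}^{1,1/2}$ norm and mean curvature bounded by $\eps^2$. By elliptic estimates, along a subsequence $h_\pm$ converges there, as a function of $\zeta_\pm$, to a bounded harmonic function $u_\pm$.

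For $\zeta\in D_{3/4}$, let $u^*_\pm(\zeta)$ be the largest limit of $h_\pm(x_k)$ along subsequences of points $x_k\in M_\pm(E_k)$ with $\zeta_\pm(x_k)\to\zeta$. This function is bounded and upper semicontinuous, and it equals $u_\pm$ for $t>0$. In the next two steps $\zeta_0=(y_0,0)$ is a point of the edge with $|y_0|<1/2$, and $x_0=(y_0,0,0)$.

\step{2}{We have $s^0_+u^*_-(\zeta_0)\leq s^0_-u^*_+(\zeta_0)$.}
Let $m>u^*_+(\zeta_0)$ and $m'=ms^0_-/s^0_+$. On $\Gamma$ we have $s_+h_-=s_-h_+$. Hence, for $\rho$ small, $h_-\leq m'+o(1)$ on $\Gamma\cap\overline B_\rho(x_0)$. The function
\[
\psi=|y-y_0|^2+(n-1)\,t\,(2\rho-t)
\]
satisfies $\Delta\psi=-2$, and $\psi\geq|\zeta-\zeta_0|^2$ for $0\leq t\leq\rho$. So, for $K$ large, $h_--K\psi(\zeta_-)\leq m'+o(1)$ both on $\Gamma\cap\overline B_\rho(x_0)$ and on $M_-\cap\partial B_\rho(x_0)$. By the maximum principle this holds on all of $M_-\cap B_\rho(x_0)$. Therefore $u^*_-(\zeta_0)\leq m'$, which proves the step.

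\step{3}{Let $\varphi_\pm$ be smooth near $\zeta_0$, with $s^0_+\varphi_-=s^0_-\varphi_+$ on the edge. If $u^*_\pm\leq\varphi_\pm$ and $u^*_+(\zeta_0)=\varphi_+(\zeta_0)$, then $s^0_+\partial_t\varphi_++\delta^0s^0_-\partial_t\varphi_-\geq0$ at $\zeta_0$.}
Suppose not, and pick $\ell_\pm>\partial_t\varphi_\pm(\zeta_0)$ with
\begin{equation}\label{wrong}
s^0_+\ell_++\delta^0s^0_-\ell_-<0\,.
\end{equation}
If $s^0_-=0$, we can and do take $\ell_-\geq2$. Set $g(y)=\varphi_+(y,0)/s^0_++|y-y_0|^2$ and
\begin{align*}
\psi_+=s^0_+g+\ell_+t-Kt^2\,, && \psi_-=s^0_-g+|y-y_0|^2+\ell_-t-Kt^2\,.
\end{align*}
We fix $K$ so that $\Delta\psi_\pm\leq-2$ near $\zeta_0$. Then we fix $\rho$ so small that $\psi_\pm>\varphi_\pm$ for $0<|\zeta-\zeta_0|\leq\rho$ and $t\geq0$.

Given a constant $m_k$, let $q=x_e-\eps(g(y)+m_k)$ and
\begin{align*}
\Phi_+=s_+q+c_+x_n-\eps\big(\ell_+t_+-Kt_+^2\big)\,, && t_+=x_n/s_+\,.
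\end{align*}
On $M_+$ we have $\Phi_+/\eps=h_+-\psi_+(\zeta_+)-s_+m_k+o(1)$. Choose $m_k$ so that the maximum of $\Phi_+$ on $M_+\cap\overline B_\rho(x_0)$ is zero, and let $x_k$ be a maximum point. Along a subsequence, $m_k\to0$ and $x_k\to x_0$. Since $\mathcal M\Phi_+\geq\eps$, the maximum principle gives $x_k\in\Gamma$. Thus
\begin{equation}\label{qsign}
q(x_k)=0\,,\qquad\qquad -C\eps\leq q\leq0\quad\text{on }\Gamma\cap\overline B_\rho(x_0)\,.
\end{equation}
We have $\nabla\Phi_+(x_k)=s_+\nabla q+(c_+-\eps\ell_+/s_+)e_n$, where $\nabla q$ is horizontal and $|\nabla q|=1+O(\eps^2)$. So $M_+$ satisfies the hypothesis of Lemma~\ref{edge} at $x_k$, with the direction of $\nabla q(x_k)$ and with
\begin{equation}\label{angle+}
\cos\vartheta_+=c_+-\eps s_+\ell_++O(\eps^2)\,.
\end{equation}
We claim that $M_-$ satisfies it too, with the same direction and with
\begin{equation}\label{angle-}
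\cos\vartheta_-=c_-+\eps s_-\ell_-+O(\eps^2)\,.
\end{equation}

Suppose first that $s_--\eps c_-\ell_-<\eps$ along a subsequence. Then $s_-=O(\eps)$, so $\ell_-\geq2$, and this forces $c_-=1-O(\eps^2)$. Hence $\vartheta_-=0$ satisfies~\eqref{angle-}, and this angle is allowed because $x_n\leq0$ on $M_-$.

Otherwise $s_--\eps c_-\ell_-\geq\eps$ for large $k$. Let $y_k$ be the $y$-component of $x_k$, and let
\begin{align*}
\Phi_-=s_-q+c_-x_n-\eps\big(|y-y_k|^2+\ell_-t_--Kt_-^2\big)\,, && t_-=c_-q-s_-x_n\,.
\end{align*}
On $M_-$ we have $\Phi_-/\eps=h_--\psi_-(\zeta_-)+o(1)$, which is negative on $\partial B_\rho(x_0)$ for large $k$. On $\Gamma\cap\overline B_\rho(x_0)$, by~\eqref{qsign},
\[
\Phi_-\leq q\,\big(s_--\eps c_-\ell_-+\eps Kc_-^2q\big)\leq0\,.
\]
Since $\mathcal M\Phi_-\geq\eps$, the maximum principle gives $\Phi_-\leq0$ on $M_-\cap B_\rho(x_0)$. Moreover $\Phi_-(x_k)=0$ and
\[
\nabla\Phi_-(x_k)=(s_--\eps c_-\ell_-)\nabla q+(c_-+\eps s_-\ell_-)e_n\,.
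\]
This proves the claim.

Lemma~\ref{edge}, together with~\eqref{snellW}, \eqref{angle+} and~\eqref{angle-}, now gives $s_+\ell_++\delta s_-\ell_-\geq-C\eps$. This contradicts~\eqref{wrong}.

\step{4}{Uniform convergence up to the edge.}
On the sphere $\{|\zeta|=1/2\}$, extend $s^0_+u_++\delta^0s^0_-u_-$ evenly in $t$, and extend $s^0_+u_--s^0_-u_+$ oddly. Let $v_{\rm ev}$ and $v_{\rm odd}$ be the Poisson integrals of these two functions, and define $v_\pm$ on $D_{1/2}$ by
\begin{align*}
s^0_+v_++\delta^0s^0_-v_-=v_{\rm ev}\,, && s^0_+v_--s^0_-v_+=v_{\rm odd}\,.
\end{align*}
The determinant of this system is at least $a^2$. So $v_\pm$ are bounded and harmonic, their ${\rm C}^2$ norms on $D_{1/4}$ are at most $C(n,a)$, and they agree with $u_\pm$ on $\{|\zeta|=1/2,\,t>0\}$. On the edge,
\begin{align}\label{linear}
s^0_+v_-=s^0_-v_+\,, && s^0_+\partial_tv_++\delta^0s^0_-\partial_tv_-=0\,.
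\end{align}

We show that $u^*_\pm\leq v_\pm$. Let $\Theta$ be the Poisson integral of $|t|^{-1/2}$, and let $\chi=\Theta+2-t-t^2$. Then $\chi\geq1$, $\Delta\chi=-2$, and $\partial_t\chi=-1$ on the edge. Moreover $\chi\to+\infty$ at the points with $|\zeta|=1/2$ and $t=0$. Hence, for any $\kappa>0$, a positive supremum of $u^*_\pm-v_\pm-\kappa\chi$ on $D_{1/2}$ is attained at a point of the edge.

If $s^0_-=0$, Step 2 gives $u^*_-\leq0=v_-$ on the edge, and letting $\kappa\to0$ we get $u^*_-\leq v_-$ on $D_{1/2}$. If $s^0_->0$, Step 2 gives $(u^*_--v_-)/s^0_-\leq(u^*_+-v_+)/s^0_+$ on the edge. Let $m\geq0$ be the positive part of the supremum of $(u^*_+-v_+)/s^0_+-\kappa\chi$. In both cases we obtain
\[
u^*_\pm\leq\varphi_\pm:=v_\pm+s^0_\pm(\kappa\chi+m)\qquad\text{on }D_{1/2}\,.
\]
If $m>0$, equality holds for the sign $+$ at a point of the edge. There, by~\eqref{linear},
\[
s^0_+\partial_t\varphi_++\delta^0s^0_-\partial_t\varphi_-=-\kappa\big((s^0_+)^2+\delta^0(s^0_-)^2\big)<0\,,
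\]
against Step 3. So $m=0$, and letting $\kappa\to0$ gives $u^*_\pm\leq v_\pm$.

Passing to the complements of $E$ and $W$ changes the signs of $h_\pm$ and $v_\pm$, and gives the opposite bound. We conclude that
\begin{equation}\label{uniform}
h_\pm-v_\pm(\zeta_\pm)\to0\qquad\text{uniformly on }M_\pm\cap B_{1/4}\,,
\end{equation}
where $v_\pm$ is defined by the same formulas for $t<0$.

\step{5}{The new wedge.}
By~\eqref{linear}, we can write $v_\pm=s^0_\pm(b_0+b\cdot y)+d_\pm t+O(|\zeta|^2)$ with $s^0_+d_++\delta^0s^0_-d_-=0$. Put $\xi=\eps b_0e$ and $e'=(e-\eps b)/|e-\eps b|$. Let $\theta'_-$ be the point of $[0,\pi]$ nearest to $\theta_--\eps d_-$.

We claim that $\theta'_-=\theta_--\eps d_-+o(\eps)$. This is clear if $s^0_->0$. If $s^0_-=0$, we use that $x_n=-s_-t+\eps c_-h_-\leq0$ on $M_-$. It gives $\liminf s_-/\eps\geq c^0_-v_-(0,t)/t$ for small $t>0$. Hence $\liminf s_-/\eps\geq c^0_-d_-$, and the claim follows.

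Define $\theta'_+$ by~\eqref{snellW}. Then $\theta'_+=\theta_++\eps d_++o(\eps)$, and the resulting wedge $W'$ has normals
\[
\nu'_\pm=\nu_\pm-\eps(s_\pm b+d_\pm\eta_\pm)+o(\eps)\,.
\]
By~\eqref{uniform}, for large $k$,
\[
|(x-\xi)\cdot\nu'_\pm|\leq C\tau^2\eps\qquad\text{on }M_\pm\cap\overline B_{2\tau}\,.
\]
Since $x_n\geq0$ on $M_+$, in this ball $M_+$ is within $C\tau^2\eps$ of $\Pi'_++\xi$, and $\Gamma$ is within $C\tau^2\eps$ of $L'+\xi$.

It remains to check that $M_-$ does not extend past the new edge. Given $\bar x\in M_-\cap B_\tau$, with $y$-component $\bar y$, consider
\[
\Phi=-(x-\xi)\cdot\eta'_-+\big((x-\xi)\cdot\nu'_-\big)^2-\sqrt\eps\,|y-\bar y|^2\,.
\]
On $M_-$ we have $\mathcal M\Phi=2+o(1)$ and $(x-\xi)\cdot\eta'_-\geq-C\eps$. On $M_-\cap\partial B_{2\tau}$, either $|y-\bar y|\geq\tau/2$ or $(x-\xi)\cdot\eta'_-\geq\tau$, so $\Phi<0$ for large $k$. On $\Gamma$ we have $\Phi\leq C\tau^2\eps$. The maximum principle gives $\Phi(\bar x)\leq C\tau^2\eps$, so $(\bar x-\xi)\cdot\eta'_-\geq-C\tau^2\eps$.

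Thus $E$ is $C\tau^2\eps$-close to $W'+\xi$ in $B_\tau$. If $0\in\Gamma$, Lemma~\ref{location} in $B_{\tau/2}(\xi)$ shows that $0$ is within $C\tau^2\eps$ of $L'+\xi$. We can then replace $\xi$ by $0$, at the cost of a larger constant.
\end{proof}

We pass to almost minimizers by a penalization, in the spirit of~\cite{CL}, and then we iterate.

\begin{corollary}\label{iterate}
Let $\delta\geq a$, let $W$ be $2a$-admissible, and let $\eps\leq\eps_1(n,a,\sigma)$. Suppose that $E$ is an $\eps^{2n+2}r^\sigma$-almost minimizer in $B_r$ for every $r\leq1$, that $0\in\Gamma$, and that $E$ is $\eps$-close to $W$ in $B_1$. Then there is a wedge $W_0$ with $|W_0-W|\leq C\eps$ such that $E$ is $C\eps r^{1+2\gamma}$-close to $W_0$ in $B_r$ for every $r\leq1$. Here $C=C(n,a,\sigma)$.
\end{corollary}
\begin{proof}
We first perform one step, assuming only that $W$ is $a$-admissible. Let $F$ minimize $J(F;B_{15/16})+\delta\eps^2|F\Delta E|$ among the sets with $F\Delta E\subset B_{7/8}$. Then $F$ is a $\delta\eps^2$-minimizer in $B_{7/8}$, and by Lemma~\ref{density}(a)
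\[
\delta\eps^2|E\Delta F|\leq J(E;B_{15/16})-J(F;B_{15/16})\leq\eps^{2n+2}P(E\Delta F)\leq C\eps^{2n+2}\,.
\]
So $|E\Delta F|\leq C\eps^{2n}$. By the density estimates, in $B_{3/4}$ each of $\partial E$ and $\partial F$ lies within $C\eps^2$ of the other. In particular, $F$ is $2\eps$-close to $W$ in $B_{1/2}$.

Proposition~\ref{flat}, rescaled, gives $W'$ and $\xi$ such that $F$ is $C\tau^2\eps$-close to $W'+\xi$ in $B_{2\tau}$. For small $\eps$ the same is true of $E$ in $B_\tau$. Since $0\in\Gamma(E)$, Lemma~\ref{location} again allows us to take $\xi=0$. We fix $\tau$ with $C\tau^2\leq\tau^{3/2}$. Then $E/\tau$ is $\tau^{2\gamma}\eps$-close to $W'$ in $B_1$, and $|W'-W|\leq C\eps$.

Since $2\gamma(2n+2)=\sigma$, the set $E/\tau$ satisfies the hypotheses with $\tau^{2\gamma}\eps$ in place of $\eps$, and we can repeat the step. The distances between consecutive wedges add up to at most $C\eps$. So all the wedges are $a$-admissible, and they converge to the required $W_0$.
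\end{proof}

\subsection{Regularity near flat points}
We call $z\in\Gamma$ \emph{flat} if some blow-up of $\Psi_z(E)$ at the origin is a wedge.

\begin{proposition}\label{structure}
Let $E$ be isoperimetric, or a minimizer of $J$ with $\delta<1$. Near a flat point $x_0$, alternative {\rm(ii)} of Theorem~\ref{A} holds, and $\partial E$ is a Lipschitz graph.
\end{proposition}
\begin{proof}
By Lemma~\ref{almost} and continuity, Corollary~\ref{iterate} applies to a fixed dilation of $\Psi_z(E)$ for all $z\in\Gamma$ near $x_0$. Up to a rigid motion, $\Psi_z$ moves the points of $B_r(z)$ by at most $Cr^{1+\alpha}$. We thus obtain rotated wedges $W_z$, with faces $\Pi_\pm(z)$, edge $L_z$ and normals $\nu_\pm(z)$ satisfying~\eqref{snell}. Using also Lemma~\ref{location}, for all small $r$,
\begin{equation}\label{approx}
\begin{gathered}
E\text{ is }Cr^{1+2\gamma}\text{-close to }z+W_z\text{ in }B_r(z)\,,\\
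M_\pm\cap B_r(z)\text{ is within }Cr^{1+2\gamma}\text{ of }z+\Pi_\pm(z)\,.
\end{gathered}
\end{equation}
Comparing these approximations for $z$ and $z'$ at the scale $|z-z'|$, we get
\begin{equation}\label{holderedge}
|\nu_\pm(z)-\nu_\pm(z')|\leq C|z-z'|^{2\gamma}\,.
\end{equation}

Let $x\in\partial E\setminus\Gamma$, let $z$ be a nearest point of $\Gamma$, and let $d=d(x)=|x-z|$. We claim that
\begin{equation}\label{noholes}
\dist(x,z+L_z)\geq d/2\qquad\text{if $x$ is close to $x_0$.}
\end{equation}
Otherwise~\eqref{noholes} fails along a sequence $x_j\to x_0$. By~\eqref{approx}, a subsequence of the sets $E_j=\Psi_{z_j}(E)/d_j$ converges to a wedge $W$. There is a ball $B$ of radius $1/4$, centered on the edge of $W$, which misses $\Gamma(E_j)$ for large $j$. So the upper trace of $E_j$ is constant on $B\cap H^0$, and up to taking complements it is zero.

Given a competitor $F$ for $E_j\cap H^+$ in $B$, compare $E_j$ with $(F\cap H^+)\cup(E_j\setminus H^+)$. Since $\delta\leq1$ and $P(F\cap H^+;B)\leq P(F;B)$, this shows that $E_j\cap H^+$ is an $o(1)$-almost minimizer of the perimeter in $B$. Hence $W\cap H^+$ minimizes the perimeter in $B$. This is absurd, because its boundary has a corner along the edge. The claim is proved.

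By~\eqref{approx} and~\eqref{noholes}, for a small $\kappa>0$ the ball $B_{10\kappa d}(x)$ misses $S$ if $x\in M_+$, and misses $M_+$ if $x\in M_-$. By Lemmas~\ref{almost} and~\ref{density}(c), $E$ is a $Cr^\sigma$-almost minimizer of the perimeter in every ball of radius $r$ contained in $B_{2\kappa d}(x)$; for a ball which meets $S$, we flatten $S$ at a point of that ball. Moreover, $E$ is $Cd^{1+2\gamma}$-close to a half-space in $B_{2\kappa d}(x)$. By Theorem~\ref{classical}, $\partial E\cap B_{\kappa d}(x)$ is a graph, and on it
\begin{align}\label{interior}
|\nu-\nu_\pm(z)|\leq Cd^\gamma\,, && [\nu]_{{\rm C}^{0,\gamma}}\leq C\,.
\end{align}

Set $\nu_\pm=\nu$ on $M_\pm\setminus\Gamma$. For $x,\,x'\in M_\pm$ near $x_0$ we have
\begin{align*}
|\nu_\pm(x)-\nu_\pm(x')|\leq C|x-x'|^\gamma\,, && |(x-x')\cdot\nu_\pm(x)|\leq C|x-x'|^{1+\gamma}\,.
\end{align*}
Indeed, if $|x-x'|<\kappa d(x)$ this follows from~\eqref{interior}. Otherwise $x$, $x'$ and their nearest points on $\Gamma$ lie in a ball $B_r(z)$ with $r\leq C|x-x'|$, and we use~\eqref{approx}, \eqref{holderedge} and~\eqref{interior}. By Whitney's extension theorem, near $x_0$ the set $M_\pm$ is contained in a ${\rm C}^{1,\gamma}$ hypersurface $\widetilde M_\pm$ with normal $\nu_\pm$.

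The hypersurface $\widetilde M_+$ is transversal to $S$. The set $M_+\setminus\Gamma$ is nonempty, open and closed in the part of $\widetilde M_+$ on the heavy side, so the two coincide near $x_0$. Thus $\Gamma=\widetilde M_+\cap S$ is a ${\rm C}^{1,\gamma}$ manifold of dimension $n-2$. It divides $\widetilde M_-$ into two halves, and $M_-\setminus\Gamma$ is open and closed in $\widetilde M_-\setminus\Gamma$. By~\eqref{approx} at $x_0$, it is exactly one of the halves. Finally, the two sheets form a Lipschitz graph in the direction $\nu_+(x_0)+\nu_-(x_0)$.
\end{proof}

\subsection{The non-flat points}
Let $\delta<1$. A \emph{singular cone} is a minimizer of $J$ in $\R^m$, with $m\geq2$, which is a cone, has $0\in\Gamma$, and is not a wedge. We denote by $m(\delta)$ the least dimension in which a singular cone exists.

\begin{lemma}\label{reduction}
Let $E$ be isoperimetric. For every $m$, the set of non-flat points $z\in\Gamma$ with $m(\delta(z))\geq m$ has dimension at most $n-m$. For a singular cone in $\R^{m(\delta)}$, all the points of $\Gamma\setminus\{0\}$ are flat.
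\end{lemma}
\begin{proof}
We check the three ingredients of Federer's dimension reduction~\cite[Chapter~28]{Maggi}.

First, blow-ups are cones. Let $j(r)=J(\Psi_z(E);B_r)$, and let $i(r)$ be the integral of $w$ over $\partial^*\Psi_z(E)\cap\partial B_r$. By the coarea formula, $i\leq j'$ a.e. The weight $w$ is invariant under dilations, so comparison with the cone over the slice gives $j\leq(1+Cr^\sigma)\,r\,i/(n-1)$. Hence $e^{Cr^\sigma}r^{1-n}j(r)$ is nondecreasing. By compactness, every blow-up at $z\in\Gamma$ is a minimizer with $0\in\Gamma$ for which $r^{1-n}j(r)$ is constant. For such a minimizer the two inequalities give $i=j'$. By the coarea formula $x\cdot\nu=0$ a.e., so it is a cone.

Second, non-flatness passes to the limit. Suppose that a blow-up sequence converges to $F$, and that points $x_k$ of the sets $\Gamma$ converge to $x$, so that $x\in\Gamma(F)$. If $x$ is flat, then $F$ is close to a wedge in some small ball around $x$. Corollary~\ref{iterate} then applies at $x_k$ for large $k$, so $x_k$ is flat.

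Third, $\Gamma$ is horizontal and $J$ is invariant under horizontal translations. Hence a blow-up of a minimizing cone at a point $x\in\Gamma\setminus\{0\}$ is a cylinder in the direction $x$. By slicing, its section is a minimizing cone in $\R^{n-1}$ for the same $\delta$.
\end{proof}

\begin{lemma}\label{lowdim}
We have $m(\delta)\geq4$ for every $\delta\in(0,1)$.
\end{lemma}
\begin{proof}
The boundary of a minimizing cone in $\R^2$ consists of an even number of rays. If $0\in\Gamma$, at least one of them lies in $H^+$. Two rays at an angle smaller than $\pi$ cannot both lie in $H^+$, nor both in $\overline{H^-}$, since cutting a corner would decrease $J$. So there are exactly one ray in $H^+$ and at most two in $\overline{H^-}$, hence exactly one by parity. Moving the vertex along $H^0$ gives~\eqref{snellW}, so the cone is a wedge.

Now take a singular cone in $\R^3$. By Lemma~\ref{reduction} and Proposition~\ref{structure}, its link is a union of disjoint simple closed curves in $\Sph^2$, which are geodesic off $\Gamma$. Each arc in $H^+$ is half of a great circle. Two such arcs have different endpoints, so they would cross. Thus there is exactly one, and $\Gamma\cap\Sph^2$ is a pair of antipodal points $\pm v$. The arc of $M_-$ issuing from $v$ is then half of a great circle. Any other curve would be a full great circle, and it would meet the arcs joining $v$ and $-v$. So the cone is a cylinder in the direction $v$, and by the planar case it is a wedge, a contradiction.
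\end{proof}

\begin{proof}[Proof (of Theorem~\ref{A})]
Let $\Sing E$ be the set of points of $\partial E$ near which neither (i) nor (ii) holds. It is closed. Each point of $\partial E\setminus\Gamma$ has a neighborhood which misses $S$ or misses $M_+$. There Theorem~\ref{classical} applies, by Lemmas~\ref{almost} and~\ref{density}(c). So (i) holds on $\partial E\setminus\Gamma$ outside a set of dimension at most $n-8$. At the flat points of $\Gamma$, (ii) holds by Proposition~\ref{structure}. By Lemmas~\ref{reduction} and~\ref{lowdim}, the other points of $\Gamma$ form a set of dimension at most $n-4$, which is empty if $n\leq3$.
\end{proof}

\section{Proof of the estimates on the singular set}

By Lemma~\ref{reduction}, Theorem~\ref{B} amounts to three lower bounds for $m(\delta)$. Throughout this section $E$ is a singular cone in $\R^n$, where $4\leq n=m(\delta)\leq7$. Its boundary is a smooth minimal hypersurface off $\Gamma$, and Proposition~\ref{structure} applies on $\Gamma\setminus\{0\}$.

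We call \emph{pieces} the connected components of $(\partial E\setminus\Gamma)\cap\Sph^{n-1}$, and also the cones over them. On a piece of the link we have $\Delta x_n=-(n-2)x_n$. By the strong maximum principle, a piece either lies in $H^0$ or does not meet it. We call it \emph{horizontal} in the first case and \emph{free} in the second. Every piece has a nonempty boundary, contained in $\Gamma$. Indeed, integrating the equation shows that a piece without boundary is the whole equator. But $E$ has a piece in $H^+$, whose boundary gives points of $\Gamma$ on the equator.

Write $\nu=se+ce_n$, where $e$ is a horizontal unit vector, $s\geq0$ and $c=\nu\cdot e_n$. Since $x$ is tangent to $\partial E$, we have $s\geq|x_n|/|x|$, so $s>0$ on the free pieces. At a point of $\Gamma\setminus\{0\}$ with $s_-=0$, Hopf's lemma in ${\rm C}^{1,\gamma}$ domains shows that the adjacent lower piece is horizontal. So each component of $\Gamma\setminus\{0\}$ is of one of two types. On a \emph{two-sided} component, $s_->0$ and $|c_+|<\delta$. On a \emph{capillary} component, the lower piece is horizontal and $c_+=\pm\delta$.

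Near a point of $\Gamma\setminus\{0\}$, the free pieces form a graph $x_e=g(y,x_n)$. In the two-sided case, $g$ is a weak solution of $\Div\big(w\nabla g/\sqrt{1+|\nabla g|^2}\big)=0$. In the capillary case, it solves the minimal surface equation for $x_n>0$ with a constant conormal derivative. Difference quotients in $y$ and Schauder estimates show that all the pieces are smooth up to $\Gamma\setminus\{0\}$.

On the free pieces, let $\eta=se_n-ce$ and let $A=\nabla\nu$. Let $K$ be the second fundamental form of the horizontal slices with respect to $e$, and let $h=\tr K$. If $\tau_i$ is an orthonormal frame of a slice, minimality gives
\begin{align}\label{frame}
A(\tau_i,\tau_j)=sK_{ij}\,, && A(\tau_i,\eta)=\frac{\partial_{\tau_i}c}s\,, && A(\eta,\eta)=-sh\,, && \partial_\eta c=-s^2h\,.
\end{align}
The quantities $e$, $K$, $h$ and $p:=wc$ have the same value on the two sides of $\Gamma$. For $p$, this is Snell's law.

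The first lemma is a stability inequality with no boundary term, analogous to that of Sternberg and Zumbrun~\cite{SZ}.

\begin{lemma}\label{stability}
Let $M'$ be the closure of the union of the free pieces of $\partial E$. Let $\varphi$ be continuous on $M'$, smooth on each closed piece, and compactly supported away from $0$. Then
\[
\int_{M'}w\Big(|A|^2-\frac{|\nabla c|^2}{s^2}\Big)\varphi^2\leq\int_{M'}w\,s^2|\nabla\varphi|^2\,.
\]
\end{lemma}
\begin{proof}
Extend $Z=\varphi e$ to a compactly supported horizontal Lipschitz field, smooth on each closed piece. For small $t$, the map $x\mapsto x+tZ$ is bi-Lipschitz and preserves $w$. By minimality,
\[
\int_{\partial E}w\Big(|(\nabla Z)^\perp|^2+(\tr B)^2-\tr(B^2)\Big)\geq0\,,
\]
where $B$ is the tangential part of $\nabla Z$. On a free piece, by~\eqref{frame}, the bracket equals
\[
s^2|\nabla\varphi|^2-\big(|K|^2-h^2\big)\varphi^2+\frac c{s^2}\,\nabla c\cdot\nabla(\varphi^2)\,.
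\]
From~\eqref{frame} and $\Delta c=-|A|^2c$ we also get
\begin{align*}
s^2\big(|K|^2-h^2\big)=|A|^2-\frac{2|\nabla c|^2}{s^2}\,, && \Div\frac{c\nabla c}{s^2}=\frac{|\nabla c|^2}{s^2}-c^2\big(|K|^2-h^2\big)\,.
\end{align*}
Integrating the last term of the bracket by parts, we obtain the interior terms of the statement. We also obtain the boundary terms $\pm\int_\Gamma wc_\pm h\varphi^2$ from the upper and the lower side.

On a horizontal piece the bracket is $\Div(Z\Div Z-\nabla_ZZ)$, and the outer conormal is $-c_-e$. So such a piece contributes only the same boundary term $-\int_\Gamma\delta c_-h\varphi^2$. All the boundary terms cancel, because $c_+=\delta c_-$.
\end{proof}

\begin{lemma}\label{four}
If $\delta>1/4$, then $m(\delta)\geq5$.
\end{lemma}
\begin{proof}
Let $n=4$, and let $\Sigma$ be a connected component of $M'\cap\Sph^3$. It is a compact orientable surface, creased along two-sided curves and bounded by capillary curves. Put $\Sigma_\pm=\Sigma\cap H^\pm$, and note that $\Sigma_+\neq\emptyset$. Let $\pm\lambda$ be the principal curvatures, and let $\mu=x_n^2/s^2\in[0,1]$. Then $|A|^2=2\lambda^2$ and $|\nabla c|^2=\lambda^2s^2(1-\mu)$. We separate variables in Lemma~\ref{stability} and use the sharp constant $1/4$ in Hardy's inequality. This gives
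\[
\int_\Sigma w\lambda^2(1+\mu)\varphi^2\leq\int_\Sigma ws^2\Big(|\nabla\varphi|^2+\frac{\varphi^2}4\Big)\,.
\]
We choose $\varphi=(1-p^2)^{-1/2}$, which is continuous on $\Sigma$. Since $s^2\varphi^2\leq1$ and $w\leq1$, we have
\[
s^2|\nabla\varphi|^2=\lambda^2(1-\mu)\,p^2\varphi^2\,(ws^2\varphi^2)^2\leq\lambda^2(1-\mu)\,p^2\varphi^2\,.
\]
Hence $\int_\Sigma w\lambda^2\big(1+\mu(1+p^2)\varphi^2\big)\leq\frac14\int_\Sigma w$, and in particular
\begin{equation}\label{stab4}
\int_{\Sigma_+}\lambda^2\Big(1+\frac{2c^2\mu}{s^2}\Big)+\delta\int_{\Sigma_-}\lambda^2\leq\frac{|\Sigma_+|+\delta|\Sigma_-|}4\,.
\end{equation}

The Gauss curvature of $\Sigma$ is $1-\lambda^2$, and the geodesic curvature of $\partial\Sigma_\pm$ is $\pm c_\pm h$. Choose $\delta'<\delta$ so that $|c_+|\leq\delta'$ on the two-sided curves. Let $G$ be the odd continuous function with $G(c)=(1-1/\delta)c$ on $[0,\delta']$, with $G(c)=c$ on $[\delta,1]$, and affine in between. Then $G(c_+)=c_+-c_-$ on the two-sided curves and $G(c_+)=c_+$ on the capillary ones. By the Gauss--Bonnet theorem,
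\[
2\pi\chi(\Sigma)=\int_\Sigma(1-\lambda^2)+\int_{\partial\Sigma_+}G(c)\,h\,.
\]
We have $G'\geq1-1/\delta$ and $cG(c)\leq c^2$. So the last identity in~\eqref{frame} gives
\[
\int_{\partial\Sigma_+}Gh=\int_{\Sigma_+}\Div\frac{G\nabla c}{s^2}=\int_{\Sigma_+}\lambda^2\Big(G'(1-\mu)-\frac{2cG\mu}{s^2}\Big)\geq\int_{\Sigma_+}\lambda^2\Big(1-\frac1\delta-\frac{2c^2\mu}{s^2}\Big)\,.
\]
Combining this with~\eqref{stab4} divided by $\delta$, we get
\[
2\pi\chi(\Sigma)\geq\Big(1-\frac1{4\delta}\Big)|\Sigma_+|+\frac34\,|\Sigma_-|>0\,.
\]
Thus $\Sigma$ is a sphere or a disc.

We now adapt Hopf's argument. Fermi coordinates along the creases make $\Sigma$ a smooth surface with a Lipschitz metric. In the Fermi frame $(\tau,\eta)$, the Hopf differential has the coefficient $\phi=A(\tau,\tau)-iA(\tau,\eta)$. The Codazzi equations give $|(\partial_\tau+i\partial_\eta)\phi|\leq C|\phi|$ on each side. On a crease, by~\eqref{frame},
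\[
\phi=sh-i\,\frac{\partial_\tau p}{ws}\,,\qquad\text{so that}\qquad\phi_-=a_1\operatorname{Re}\phi_++i\,a_2\operatorname{Im}\phi_+\,,
\]
with $a_1=s_-/s_+$ and $a_2=s_+/(\delta s_-)$. Extend $a_1$ and $a_2$ to smooth positive functions on $\Sigma_+$, equal to $1$ outside thin collars of the creases. Let $\psi=a_1\operatorname{Re}\phi+i\,a_2\operatorname{Im}\phi$ on $\Sigma_+$, and let $\psi=\phi$ on $\Sigma_-$.

Then $\psi$ defines a Lipschitz quadratic differential on $\Sigma$. Locally it satisfies $|\bar\partial\psi|\leq k|\partial\psi|+C|\psi|$ with $k<1$. It is real along the capillary curves, where $p$ is constant. So, if $\Sigma$ is a disc, $\psi$ extends by reflection to the double, with the same properties. By the representation theorem of Bers and Nirenberg~\cite{BN}, $\psi$ is locally of the form $e^u\,F\circ\varrho$, with $u$ continuous, $F$ holomorphic and $\varrho$ quasiconformal. Hence either $\psi\equiv0$, or its zeros are isolated and have positive index. On a sphere the indices add up to $-4$, so $\psi\equiv0$.

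Therefore all the pieces are totally geodesic. Each upper piece is half of a great sphere, bounded by a great circle of the equator. Two such circles would meet, so there is only one upper piece. The only other piece is then half of a great sphere with the same boundary. So $E$ is a wedge, a contradiction.
\end{proof}

\begin{lemma}\label{strong}
There is $\delta_0>0$ such that $m(\delta)\geq8$ for $\delta<\delta_0$.
\end{lemma}
\begin{proof}
Let $E_k$ be singular cones in $\R^n$, with $n\leq7$ and $\delta_k\to0$. Removing an upper or a lower half-ball shows that their Euclidean perimeters are locally bounded, uniformly in $k$. So a subsequence converges to a cone $F$.

The set $F\cap H^+$ minimizes $P(\,\cdot\,;H^+)$ with a free boundary on $H^0$, and it is nontrivial by Lemma~\ref{density}(b). Its even reflection minimizes the perimeter, so it is a half-space $\{x_e<0\}$. Let $\Pi=\{x_e=0,\,x_n\geq0\}$, and let $L$ be the boundary of $\Pi$. By Lemma~\ref{density}(b), the sets $M_+(E_k)$ accumulate only on $\Pi$. This has two consequences. First, by Lemma~\ref{density}(c), the set $M=\partial F\setminus\Pi\subset\overline{H^-}\setminus L$ is a smooth minimal cone, and $\partial E_k$ accumulates only on $\partial F$. Second, the upper traces of $E_k$ converge in $L^1_{\rm loc}(H^0)$. Dividing the minimality inequality by $\delta_k$, we see that $F$ minimizes the Euclidean perimeter under compact changes which leave $F\cap H^+$ fixed.

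We show that $M$ is a union of half-hyperplanes, as in Allard's boundary lemma~\cite{Allard}. Write $x_e-ix_n=\varrho\exp(i\vartheta)$, so that $\vartheta\in[0,\pi]$ on $M$. The field $R=\varrho^2\nabla\vartheta$ is a Killing field orthogonal to $x$. So, for a radial cutoff $\chi$,
\[
\Div_M(\chi\vartheta R)=\chi\varrho^2|\nabla^M\vartheta|^2\,.
\]
The integral of the left-hand side vanishes. Indeed $|R|=\varrho$, so cutting off at distance $r$ from $L$ costs at most a constant times the area of $M\cap\{\varrho<r\}$ in the support of $\chi$, and this tends to zero. Thus $\vartheta$ is locally constant on $M$.

So $M$ consists of finitely many half-hyperplanes bounded by $L$, and their number is odd. If there were at least three, two consecutive ones would bound a sector of $H^-$ with angle less than $\pi$. Cutting its corner along a long cylinder would decrease the perimeter. Hence there is exactly one.

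Let $\eps_k$ be the infimum of those $\eps$ for which $E_k$ is $\eps$-close in $B_1$ to a wedge with parameter $\delta_k$. We have just shown that $\eps_k\to0$, and $\eps_k>0$ because $E_k$ is not a wedge. Since $E_k$ is a cone, Proposition~\ref{flat} with $a=1/2$ and $\eps=2\eps_k$ gives $\eps_k\leq2C_0\tau\eps_k$ for large $k$. This is false if $\tau$ is small.
\end{proof}

For small jumps we need the following result of Chodosh, Edelen and Li.

\begin{theorem}[\cite{CEL}, Theorem~1.4]\label{cel}
If $3\leq n\leq d^*$, there is $\theta_0>0$ with the following property. Let $G\subset H^+\subset\R^n$ be a cone which minimizes $P(G;H^+)-\cos\theta\,P(G;H^0)$ under compact changes, with $0<\theta<\theta_0$. If $\partial G\cap H^+$ is smooth up to $H^0$ away from the origin, then it is flat.
\end{theorem}

\begin{lemma}\label{weak}
There is $\delta_1<1$ such that $m(\delta)\geq d^*+1$ for $\delta>\delta_1$.
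\end{lemma}
\begin{proof}
Let $E_k$ be singular cones in $\R^n$, with $\delta_k\to1$ and $n=m(\delta_k)\leq d^*\leq7$. A subsequence converges to a half-space. If its normal were not vertical, Corollary~\ref{iterate} would apply, with the second alternative in the definition of admissibility. Being a cone, $E_k$ would then be a wedge. So, up to taking complements, $E_k\to H^-$.

\step{1}{For large $k$, we have $p>4/5$ on $\Gamma\setminus\{0\}$.}
Otherwise there are $x_k\in\Gamma(E_k)$ with $|x_k|=1$ and $\cos\theta_+(x_k)\leq4/5$. The function
\[
\omega_k(r)=\pi\,\frac{|(E_k\Delta H^-)\cap B_r(x_k)|}{|B_r|}
\]
is continuous, and $\omega_k(1)\to0$. At the other end, $\omega_k(0^+)=(\theta_++\theta_-)/2>1/4$. Pick $r_k$ with $\omega_k(r_k)=1/8$. A subsequence of $(E_k-x_k)/r_k$ converges to a half-space through the origin, whose normal makes the angle $1/8$ with $e_n$. By Corollary~\ref{iterate}, the tangent wedges at $x_k$ converge to the same half-space. So $\omega_k(0^+)\to1/8$, a contradiction.

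\step{2}{Fix a large $k$, and let $p_0$ be the minimum of $p$ on $\Gamma\setminus\{0\}$. Then $p\geq p_0$ on every piece.}
On a horizontal piece $p$ is constant, so the claim holds. On a free piece of the link, put $b=p_0/w>4/5$ and $u=\max\{b-c,0\}$. This function vanishes on the boundary of the piece. Since $\Delta c=-|A|^2c$,
\[
\int|\nabla u|^2=-\int|A|^2cu=\int|A|^2(u^2-bu)\,.
\]
The first equality gives $\int|\nabla u|^2\leq\int|A|^2u$. The second one, together with the stability of the cone over the piece, gives $b\int|A|^2u\leq\frac{(n-3)^2}4\int u^2$. Moreover $\int|\nabla u|^2\geq(n-2)\int u^2$, because $|x_n|$ is a positive solution of $\Delta v=-(n-2)v$. Altogether,
\[
b\,(n-2)\int u^2\leq\frac{(n-3)^2}4\int u^2\,.
\]
Since $b>4/5$ and $4\leq n\leq7$, this forces $u\equiv0$.

\step{3}{Conclusion.}
By Step 2, $c>0$ everywhere. So, near each point other than the origin, $E_k$ is the region below a graph over $H^0$. Hence each vertical line other than the axis meets $\partial E_k$ at most once. Moreover, $p-p_0$ is nonnegative and superharmonic on each piece. Let $x\in\Gamma\setminus\{0\}$ be a point with $p(x)=p_0$.

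Suppose that $x$ is two-sided. Then $\partial_\eta c_+\geq0\geq\partial_\eta c_-$ at $x$. By~\eqref{frame} these two derivatives have the same sign, so both vanish. (A cancellation of this kind is used for scalar free transmission problems in~\cite{Free}.) By Hopf's lemma, $c$ is a positive constant on both adjacent pieces, so $A=0$ on them. These pieces then form the boundary of a wedge, which meets every vertical line. Thus $E_k$ is that wedge, a contradiction.

Therefore $x$ is a capillary point and $p_0=\delta_k$. By Step 2, $c=1$ on $M_-$. So all the lower pieces are horizontal and $E_k\supset H^-$. For $G\subset H^+$ we have, locally and up to an additive constant,
\[
J(G\cup H^-)=P(G;H^+)-\delta_kP(G;H^0)\,.
\]
Hence Theorem~\ref{cel} applies to $E_k\cap H^+$ for large $k$. It shows that $E_k$ is a wedge, which is again a contradiction.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{B})]
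In the proof of Theorem~\ref{A} we saw that $\Sing E\setminus\Gamma$ has dimension at most $n-8$, and that $\Sing E\cap\Gamma$ consists of non-flat points. Parts (i), (ii) and (iii) follow from Lemma~\ref{reduction}, combined with Lemmas~\ref{four}, \ref{strong} and~\ref{weak} respectively.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Allard} W.K. Allard, On the first variation of a varifold: boundary behavior, Ann. of Math. (2) \textbf{101} (1975), 418--446.
\bibitem{Almgren} F.J. Almgren, Jr., Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem, Ann. of Math. (2) \textbf{84} (1966), 277--292.
\bibitem{ACF} H.W. Alt, L.A. Caffarelli, A. Friedman, Variational problems with two phases and their free boundaries, Trans. Amer. Math. Soc. \textbf{282} (1984), 431--461.
\bibitem{BP} G. Barles, B. Perthame, Discontinuous solutions of deterministic optimal stopping time problems, RAIRO Mod\'el. Math. Anal. Num\'er. \textbf{21} (1987), 557--579.
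\bibitem{BCS} L. Beck, E. Cinti, C. Seis, Optimal regularity of isoperimetric sets with H\"older densities, arXiv:2304.05867 (2023).
\bibitem{BN} L. Bers, L. Nirenberg, On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications, Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali (Trieste, 1954), Cremonese, Roma (1955), 111--140.
\bibitem{CMV} A. Ca\~nete, M. Miranda Jr., D. Vittone, Some isoperimetric problems in planes with density, J. Geom. Anal. \textbf{20} (2010), 243--290.
\bibitem{CEL} O. Chodosh, N. Edelen, C. Li, Improved regularity for minimizing capillary hypersurfaces, Ars Inven. Anal. (2025), Paper No. 2.
\bibitem{CL} M. Cicalese, G.P. Leonardi, A selection principle for the sharp quantitative isoperimetric inequality, Arch. Ration. Mech. Anal. \textbf{206} (2012), 617--643.
\bibitem{CP1} E. Cinti, A. Pratelli, The $\eps-\eps^\beta$ property, the boundedness of isoperimetric sets in $\R^N$ with density, and some applications, J. Reine Angew. Math. \textbf{728} (2017), 65--103.
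\bibitem{CP2} E. Cinti, A. Pratelli, Regularity of isoperimetric sets in $\R^2$ with density, Math. Ann. \textbf{368} (2017), 419--432.
\bibitem{DS} G. David, S. Semmes, Quasiminimal surfaces of codimension 1 and John domains, Pacific J. Math. \textbf{183} (1998), 213--277.
\bibitem{DFM} G. De Philippis, N. Fusco, M. Morini, Regularity of capillarity droplets with obstacle, arXiv:2205.15272 (2022).
\bibitem{DM} G. De Philippis, F. Maggi, Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law, Arch. Ration. Mech. Anal. \textbf{216} (2015), 473--568.
\bibitem{DeSilva} D. De Silva, Free boundary regularity for a problem with right hand side, Interfaces Free Bound. \textbf{13} (2011), 223--238.
\bibitem{DJ} D. De Silva, D. Jerison, A singular energy minimizing free boundary, J. Reine Angew. Math. \textbf{635} (2009), 1--21.
\bibitem{JS} D. Jerison, O. Savin, Some remarks on stability of cones for the one-phase free boundary problem, Geom. Funct. Anal. \textbf{25} (2015), 1240--1257.
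\bibitem{LLTZ} Z. Li, X. Lin, M. Torres, H. Zhao, Generalized Snell's law for weighted minimal surface in heterogeneous media, Methods Appl. Anal. \textbf{10} (2003), 199--214.
\bibitem{Maggi} F. Maggi, Sets of Finite Perimeter and Geometric Variational Problems, Cambridge University Press (2012).
\bibitem{Morgan} F. Morgan, Regularity of isoperimetric hypersurfaces in Riemannian manifolds, Trans. Amer. Math. Soc. \textbf{355} (2003), 5041--5052.
\bibitem{MP} F. Morgan, A. Pratelli, Existence of isoperimetric regions in $\R^n$ with density, Ann. Global Anal. Geom. \textbf{43} (2013), 331--365.
\bibitem{OAI} OpenAI, The critical dimension for one-phase Bernoulli minimizers, preprint (2026), github.com/openai/math.
\bibitem{PS} A. Pratelli, G. Saracco, The $\eps-\eps^\beta$ property in the isoperimetric problem with double density, and the regularity of isoperimetric sets, Adv. Nonlinear Stud. \textbf{20} (2020), 539--555.
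\bibitem{Savin} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.
\bibitem{SZ} P. Sternberg, K. Zumbrun, Connectivity of phase boundaries in strictly convex domains, Arch. Ration. Mech. Anal. \textbf{141} (1998), 375--400.
\bibitem{Tam} I. Tamanini, Regularity results for almost minimal oriented hypersurfaces in $\R^N$, Quaderni del Dipartimento di Matematica dell'Universit\`a di Lecce (1984).
\bibitem{Taylor} J.E. Taylor, Boundary regularity for solutions to various capillarity and free boundary problems, Comm. Partial Differential Equations \textbf{2} (1977), 323--357.
\bibitem{Free} Regularity for free transmission problems with arbitrary phase exponents, preprint, arXiv:2612.42227.
\end{thebibliography}

\end{document}
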